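\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\def\al{\alpha}
\def\la{\lambda}
\def\om{\omega}
\def\eps{\epsilon}
\def\w{\wedge}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\F{\mathbb F}
\def\D{\mathbb D}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fc{\mathfrak c}
\def\fm{\mathfrak m}
\def\Tot{\operatorname{Tot}}
\def\ch{\operatorname{ch}}

\title[Immersions of $CP^n$ and $HP^n$]{The immersion dimension of almost all complex and quaternionic projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{immersion, projective space, Adams filtration, $K$-theory}
\subjclass[2020]{57R42, 55N15, 55T15}

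\begin{document}

\begin{abstract}
Let $\al(n)$ be the number of 1's in the binary expansion of $n$. We determine the immersion dimensions of $CP^n$ and $HP^n$ exactly for a set of $n$ of density 1, and to within 1 whenever $\al(n)$ exceeds an absolute constant. They are $4n-2\al(n)+\eps$ and $8n-2\al(n)+\eps$, where in each case $\eps$ takes one of four values, specified by explicit congruences.

There are two main steps. The first is a binomial theorem for the axial class in stable cohomotopy, which places the obstruction near the Adams vanishing line. The second shows that real $K$-theory with its Adams operations then detects the obstruction, in even as well as odd codimension.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

In \cite{DM08}, Davis and Mahowald completed the proof of the nonimmersions of $RP^n$ which they and Bruner had derived in \cite{BDM} from the spectrum tmf. The method is the one used with $BP$ in \cite{D84}. An immersion forces a power of an Euler class, the axial class, to vanish. One expands this power binomially in a chosen cohomology theory and finds a nonzero term. Behind all such work is the question of whether the chosen theory sees every obstruction, so that its nonimmersions are best possible.

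We answer that question for almost all complex and quaternionic projective spaces. For these the natural theory is real $K$-theory, and the classical results on $CP^n$ are as follows. We write $\al=\al(n)$ for the number of 1's in the binary expansion of $n$, and $\nu$ for the 2-adic valuation.

\begin{thm}\label{known}
{\rm a.} $($\cite{SS,May}$)$ $CP^n$ does not immerse in $\R^{4n-2\al-1}$. If $n$ is even, it does not immerse in $\R^{4n-2\al}$ when $\al\equiv1\bmod4$, nor in $\R^{4n-2\al+1}$ when $\al\equiv2,3\bmod 4$.

{\rm b.} $($\cite{SiS}$)$ Let $\sum c_ix^i=(\log(1+x)/x)^{2n+1-\al}$. If $CP^n$ immerses in $\R^{4n-2\al}$, then $\nu(c_\al)=\nu(c_{\al-1})<\nu(c_i)$ for all $i<\al-1$.
\end{thm}

Mayer \cite{May} proved results like (a) for $HP^n$, and Crabb \cite{C91b} refined the method. Matching immersions have come from obstruction theory in a short range of dimensions \cite{DM77,C91b,D08}. The tables in \cite{D08} give the immersion dimension of $CP^n$ for most $n$ with $\al\le7$, for some with $\al=8$, and for none with $\al>8$. For large $\al$, the best immersion recorded there is in dimension about $4n-\al$ \cite{Muk}, which leaves a gap of about $\al$.

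To state our results, let $m=n+1$ and $u=2\sinh(t/2)$, and let $[t^r]$ denote the coefficient of $t^r$. Define polynomials
$$P_r(w)=[t^r]\,e^{wt}(t/u)^{2m},\qquad Q_r(w)=[t^{2r+2}]\,\sinh(wt)\sinh(t)\,(t/u)^{4m}.$$
In the following conditions, $w$ ranges over $\Z$, the denominator is required to be nonzero, and congruences are in $\Z_{(2)}$.
\begin{itemize}
\item[(C1)] $P_\al(w)/P_\al(n)\equiv w+n+1\bmod 2$.
\item[(C2)] $P_{\al-1}(w)/P_{\al-1}(0)\in\Z_{(2)}$.
\item[(C3)] $P_\al(n)^{-1}[t^\al]\bigl(u^{-2}((1+u^8)^{-m/2}-1)\sinh(t)\,(t/u)^{2m}\bigr)\equiv0\bmod4$.
\item[(H1)] For $r=\al/2$, the ratio $Q_r(w)/Q_r(2)$ lies in $\Z_{(2)}$ for odd $w$, and is $w/2$ mod 2 for even $w$.
\item[(H2)] For $r=(\al+1)/2$, the ratio $Q_r(w)/Q_r(2)$ is $0$ mod 4 for odd $w$, and is $w/2$ mod 2 for even $w$.
\end{itemize}
Each is a finite check, since the polynomials have degree at most $\al+2$. The substitution $x=e^t-1$ gives $P_\al(w)=\sum_i\binom{w+n}ic_{\al-i}$, so (C1) is the condition in \ref{known}.b. For example, when $\al=4$ it says that $n\equiv10\bmod16$ or $n\equiv7\bmod8$.

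We call $n$ \emph{exceptional}, for either theorem below, if a condition is attached to $n$ there, the condition holds, and its denominator has $\nu>-\al+\al^{1/5}$. There is an absolute constant $\al_0$ for which the following two theorems are true.

\begin{thm}\label{CP}
If $\al\ge\al_0$ and $n$ is not exceptional, then the immersion dimension of $CP^n$ is $4n-2\al+\eps$, where $\eps$ is given by the table
$$\begin{array}{c|ll}
\al\bmod4& n\text{ even}& n\text{ odd}\\ \hline
0&0\text{ if {\rm(C1)}, else }1\quad&0\text{ if {\rm(C1)}, else }1\\
1&1&0\text{ if {\rm(C1)} and {\rm(C3)}, else }1\\
2&2&0\text{ if {\rm(C1)}, else }1\\
3&2\text{ if {\rm(C2)}, else }3&0\text{ if {\rm(C1)}, else }1.
\end{array}$$
If $\al\ge\al_0$ and $n$ is exceptional, $\eps$ is one of the two values listed for $n$.
\end{thm}

\begin{thm}\label{HP}
If $\al\ge\al_0$ and $n$ is not exceptional, then the immersion dimension of $HP^n$ is $8n-2\al+\eps$, where
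$$\eps=\begin{cases}0\text{ if {\rm(H1)}, else }1&\al\equiv0\bmod4\\
-2\text{ if {\rm(H2)}, else }-1&\al\equiv1\bmod4\\
-1&\al\equiv2\bmod4\\
0&\al\equiv3\bmod4.\end{cases}$$
If $\al\ge\al_0$ and $n$ is exceptional, $\eps$ is one of the two values listed for $n$.
\end{thm}

\begin{prop}\label{dens}
The integers $n$ which are exceptional or have $\al<\al_0$ form a set of density $0$.
\end{prop}

The new part of these theorems is the existence of the immersions. The nonimmersions are those of \cite{SS,May,SiS}, or come from the method of \cite{C91b}; we derive them together with the rest. We have not computed $\al_0$. We also do not settle the corresponding question for $RP^n$, where the obstructions of \cite{BDM} are $v_2$-periodic and we know no analogue of Section \ref{Jsec}.

In Section \ref{pfsec} we deduce Theorems \ref{CP} and \ref{HP} from a $K$-theory calculation, which is made in Section \ref{KOsec}, and a completeness theorem, which is proved in Section \ref{Jsec}.

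Section \ref{axsec} treats the axial class. A main point of \cite{DM08} was to justify its binomial expansion in tmf. We show that in stable cohomotopy the powers of 2 in the binomial coefficients survive as Adams filtration. The closest earlier results are the $bo$-primary lifting theorems of \cite{DM75,DM77}.

Section \ref{Jsec} uses the strategy of Stolz \cite{St} and Burklund, Hahn, and Senger \cite{BHS}, in which a class of high Adams filtration is shown to be detected $K(1)$-locally. Even codimension needs an additional step, in which we construct stable homotopy classes of stunted projective spaces with prescribed Hurewicz image. Proposition \ref{dens} is proved in Section \ref{denssec}.

\section{Proof of Theorems \ref{CP} and \ref{HP}}\label{pfsec}

We first put the obstruction in a form due essentially to Crabb \cite{C80,C91b}. Let $\F=\C$ or $\HH$, let $f=\dim_\R\F$, and let $M=\F P^n$. We consider immersions in $\R^N$, and write
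$$N=2fn-d,\qquad k=fn-d,$$
so that $k$ is the codimension. We assume that $\al$ is large and $|d-2\al|\le4$.

Let $L$ be the Hopf bundle over $B=\F P^{2n}$. The tangent bundle $T$ of $M$ extends over $B$ as the virtual bundle $mL-\operatorname{End}_\F(L)$. Let $\la$ be the sign representation of $C_2$, and also the associated line bundle. Put
$$Y_k=B^{(N-T)\la-T},\qquad X_k=(Y_k)_{hC_2}.$$
These definitions make sense for every $k$, with $N=k+fn$. The spectrum $X_k$ is a Thom spectrum over $B\times RP^\infty$, with bottom cell in dimension $-d$.

The geometric fixed points of $Y_k$ are $B^{-T}$. Hence the Pontryagin--Thom class $S^0\to M^{-T}\to B^{-T}$ defines $\iota\in\pi_0Y_k^{tC_2}$. Let $e_k=\partial\iota\in\pi_{-1}X_k$ be its boundary in the norm cofibration
$$X_k\to Y_k^{hC_2}\to Y_k^{tC_2}.$$
The inclusion $Y_k\to Y_{k+1}$ is an equivalence on Tate spectra, and sends $e_k$ to $e_{k+1}$.

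We will use the following diagram chase twice. Suppose that $U\to V\to W$ is a cofibration of $C_2$-spectra with $W^{tC_2}=0$, and that $\om\in\pi_0V^{hC_2}$ has image $\iota$ in $\pi_0V^{tC_2}=\pi_0U^{tC_2}$. Then
\begin{equation}\label{chase}
V^{hC_2}\to W^{hC_2}\simeq W_{hC_2}\to\Sigma U_{hC_2}\quad\text{sends $\om$ to $\pm\partial\iota$.}
\end{equation}

Let $PT=S(T)/C_2$ be the projectivized tangent bundle of $M$, and let $\D$ denote Spanier--Whitehead duality.

\begin{lem}\label{red}
$M$ immerses in $\R^N$ if and only if $e_k=0$. Moreover $\pm e_k$ is the image, under a map of spectra, of the stable cohomotopy Euler class $\gamma(N\la)\in\pi_0\D(PT^{-N\la})$.
\end{lem}
\begin{proof}
Since $2N>3fn$, an immersion exists exactly when $N\la$ has a nowhere-zero section over $PT$ \cite{HH}. Since $\dim PT<2N-2$, this happens exactly when $\gamma(N\la)=0$ \cite[\S2]{C80}. Atiyah duality gives a cofibration
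$$M^{(N-T)\la-T}\to\D(M_+)\w S^{N\la}\to\D(S(T\la)_+)\w S^{N\la}.$$
The third term is free, with orbit spectrum $\D(PT^{-N\la})$. Apply \eqref{chase} to the class in the middle term given by $S^0\subset S^{N\la}$. It shows that the resulting map $\pi_0\D(PT^{-N\la})\to\pi_{-1}X_k$ takes $\gamma(N\la)$ to $\pm e_k$. This map is an isomorphism, because the middle term is $(k-1)$-connected and the cells of $B-M$ contribute only in positive dimensions.
\end{proof}

From now on $KO$ and $KU$ are 2-complete, and $\psi=\psi^3$. Call $\om\in\pi_0(KO\w Y_k)^{hC_2}$ a \emph{solution} if $\psi\om=\om$ and $\om$ has Tate image $\iota$. If $M$ immerses, then $\iota$ lifts to $\pi_0Y_k^{hC_2}$, so there is a solution.

The underlying nonequivariant class of a solution is $\psi$-invariant, so rationally it lies in $H_0(Y_k;\Q_2)\cong H_d(B;\Q_2)$. It is therefore $h$ times the class of a cell, and we call $h$ the \emph{degree} of $\om$. We take $h=0$ if $f$ does not divide $d$. The following converse is proved in Section \ref{Jsec}.

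\begin{thm}\label{complete}
Let $\al$ be sufficiently large and $|d-2\al|\le3$. If there is a solution whose degree satisfies $h=0$ or $\nu(h)\ge\al-\al^{1/5}$, then $M$ immerses in $\R^N$.
\end{thm}

To describe the solutions, put
$$\Lambda=\begin{cases}\{(g,\theta)\in\Z_2^2:g\equiv\theta\bmod2\}&k\text{ even}\\ 0\oplus\Z_2&k\text{ odd,}\end{cases}\qquad
\Lambda(j)=\begin{cases}\Lambda&j\equiv0,\pm1\bmod8\\2\Lambda&j\equiv3,4,5\bmod8\\0\oplus2\Z_2&j\equiv2\bmod4.\end{cases}$$
The next result is proved in Section \ref{KOsec}. In it, $g=0$ if $f$ does not divide $d$.

\begin{prop}\label{crit}
{\rm a.} Let $\F=\C$, and put
$$g(w)=P_{d/2}(w),\qquad \theta(w)=\frac{2^{\lfloor k/2\rfloor}}{n!}\prod_{i=0}^{n-1}(w+n-1-2i).$$
If there is a solution of degree $h$, then $(hg(w),\theta(w))\in\Lambda$ for all $w$, and for even $n$ also $(hg(0),\theta(0))\in\Lambda(d)$. These conditions are sufficient if $n$ is even. If $n$ is odd and $d=2\al$ or $2\al-1$, they are sufficient, except that when $d=2\al\equiv2\bmod8$ it is necessary and sufficient to add {\rm(C3)}.

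{\rm b.} Let $\F=\HH$, and put
$$g(w)=Q_{d/4}(w),\qquad\theta(w)=\frac{2^{\lfloor k/2\rfloor}\,w}{(2n+1)!}\prod_{i=1}^n\bigl(w^2-(2i-1)^2\bigr).$$
There is a solution of degree $h$ if and only if $(hg(w),\theta(w))$ lies in $\Lambda(d)$ for all odd $w$ and in $\Lambda(d-4)$ for all even $w$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{CP}]
Since $\nu(n!)=n-\al$, we have $\nu(\theta(w))=\al-\lceil d/2\rceil$ if $w\equiv n\bmod2$. For the other $w$, the product is divisible by $2^nn!$, so $\theta(w)\equiv0\bmod4$. In particular there is no solution for $d=2\al+1$.

Let $d=2\al$. The first requirement of \ref{crit}.a is $hP_\al(w)\equiv w+n+1\bmod2$, and this holds for some $h$ exactly when (C1) does. If $n$ is even, then $\theta(0)$ is odd, and the extra requirement amounts to $d\equiv0\bmod8$. If $n$ is odd, (C3) is added when $\al\equiv1\bmod4$.

Let $d=2\al-1$. There is a solution, of degree 0, if $n$ is odd. If $n$ is even, there is one exactly when $d\equiv\pm1\bmod8$, that is, when $\al\equiv0,1\bmod4$.

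There remains the case of even $n$ with $\al\equiv2,3\bmod4$. For $d=2\al-2$ or $2\al-3$, all $\theta(w)$ are even and $\theta(0)\equiv2\bmod4$. If $\al\equiv2$, then $d=2\al-2$ has a solution of degree 0. If $\al\equiv3$, then $d=2\al-3$ has one. For $\al\equiv3$ and $d=2\al-2\equiv4\bmod8$, we need $hP_{\al-1}(w)$ to be even for all $w$, and to be 2 mod 4 for $w=0$. This is (C2).

In each conditional case, $h$ times the denominator of the condition is a 2-adic integer. Hence $\nu(h)\ge\al-\al^{1/5}$ unless $n$ is exceptional, and Theorem \ref{complete} supplies all the asserted immersions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HP}]
For even $w$ we have $\nu(\theta(w))=\nu(w)+\al-\lceil d/2\rceil$. For odd $w$, \eqref{thetaH} below shows that $\theta(w)\equiv0\bmod4$. Proposition \ref{crit}.b now gives the following table, in which the failures occur at $w=2$.
$$\begin{array}{c|ccc}
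\al\bmod4&\text{no solution}&\text{conditional}&\text{solution of degree }0\\ \hline
0&d=2\al+1&d=2\al&d=2\al-1\\
1&d=2\al+3&d=2\al+2&d=2\al+1\\
2&d=2\al+2&&d=2\al+1\\
3&d=2\al+1&&d=2\al
\end{array}$$
In the first conditional case, $hg(w)$ must be even for odd $w$, and $w$ mod 4 for even $w$. This is (H1). In the second, it must be 0 mod 4 for odd $w$, and $w/2$ mod 2 for even $w$. This is (H2). Apply Theorem \ref{complete} as before.
\end{proof}

\section{Real $K$-theory of the obstruction}\label{KOsec}

In this section we prove Proposition \ref{crit}, by the method of \cite{C91a,C91b}, and record some facts for Section \ref{Jsec}.

For $K=KO$ or $KU$, the Atiyah--Segal theorem \cite{AS} identifies $\pi_*(K\w S^{k\la})^{hC_2}$ with completed equivariant $K$-theory, and gives $K^{tC_2}\simeq K\otimes\Q$. An element of even degree in $\pi_*(KU\w S^{k\la})^{hC_2}$ has two \emph{characters}: its underlying class $g$, and $2^{\lfloor k/2\rfloor}$ times its Tate image, which we call $\theta$. Since the Euler class of $2\la$ is $1-\la$, the characters identify each even group with $\Lambda$. The odd groups are 0.

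Let $R(a)=\pi_a(KO\w S^{k\la})^{hC_2}$. These groups are well known. For $k=4j$, the Thom isomorphism gives $R(a)=RO(C_2)\otimes KO_{a-4j}$. For $k=4j+1$, $R(a)$ is the quotient of that group by the multiples of $1+\la$. For $k=4j-1$, it is the subgroup of multiples of $1-\la$. For $k=4j+2$, $R(a)\cong KU_a$. In this last case, for even $a$, the image of complexification consists of the conjugation-invariant elements of $\Lambda$, since these are generated by the sum of $(1,1)$ and its conjugate. Thus:
\begin{itemize}
\item If $a\equiv0\bmod4$, complexification identifies $R(a)$ with $\Lambda(a-k)$.
\item If $a\equiv2\bmod4$, then $R(a)$ is $2\Z_2\oplus0$ for $a-k\equiv0\bmod4$, and is 0 for $a-k\equiv5,6,7\bmod8$. For $a-k\equiv1,2,3\bmod8$, realification identifies it with $\Lambda/2$.
\item If $a$ is odd, $2R(a)=0$.
\end{itemize}

The virtual bundle $\xi=(fn-T)(1+\la)$ over $B\times BC_2$ has dimension 0, is trivial over the base point of $B$, and has $w_1=w_2=0$. Its Thom class $U$ gives an equivalence of Borel $C_2$-spectra
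$$KO\w Y_k\simeq\Sigma^{-fn}KO\w B_+\w S^{k\la}.$$
So $\om\in\pi_0(KO\w Y_k)^{hC_2}$ can be paired with any $y\in KU^0(B)$, giving $\om(y)\in\Lambda$. It can also be paired with $y\in KO^j(B)$, giving $\om(y)\in R(fn-j)$.

For $\F=\C$, let $v=L+L^{-1}-2$ and $y_i=(L-1)v^{i-1}$, so that $v^i$ is the realification of $y_i$. Pairing with $1,y_1,\dots,y_n$ gives an equivalence of $KO$-modules
\begin{equation}\label{split}
KO\w B_+\simeq KO\vee\bigvee_{i=1}^nKU.
\end{equation}
This can be checked after complexifying, where it holds because $1$ and the $y_i$ and $\bar y_i$ form a basis of $KU^0(B)$.

For $\F=\HH$, let $\chi_w$ be the bundle associated to the irreducible representation of $Sp(1)$ of dimension $w$. It is real for odd $w$ and quaternionic for even $w$. In the same way, pairing with $\chi_1,\dots,\chi_{2n+1}$, or with the powers of $\chi_2-2$, splits $KO\w B_+$ as a wedge of spectra $\Sigma^{4i}KO$.

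\begin{proof}[Proof of Proposition \ref{crit}]
Suppose that $\om$ has Tate image $\iota$, and that its underlying rational class is $h$ times the class of the 0-cell. The Chern character of $U$ is $\hat A(T)^2$ at $\la=1$. At $\la=-1$ it is $\hat A(T)\prod\cosh(t_i/2)^{-1}$, where the $t_i$ are the Pontryagin roots of $T$. Hence the characters of $\om(y)$ are
$$h\bigl\langle\ch(y)\hat A(T)^2,[\F P^{d/f}]\bigr\rangle,\qquad 2^{\lfloor k/2\rfloor}\bigl\langle\ch(y)\hat A(T)\textstyle\prod\cosh(t_i/2)^{-1},[M]\bigr\rangle,$$
up to signs which will not matter. Conversely, these formulas for all $y$ determine the Tate image and the underlying rational class.

The substitution $z=e^{2t}-1$ in a residue gives
$$\Theta_p(w):=[t^p]\,e^{wt}(t/\sinh t)^{p+1}=2^p\binom{(w+p-1)/2}p.$$
For $\F=\C$ we have $\hat A(T)=(t/u)^m$. So the characters of $\om(L^w)$ are $hg(w)$ and $2^{\lfloor k/2\rfloor}\Theta_n(w)=\theta(w)$.

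For $\F=\HH$ we have $\hat A(T)=(t/u)^{2m}\sinh(t)/t$ and $\ch\chi_w=\sinh(wt)/\sinh t$. So the first character of $\om(\chi_w)$ is $hg(w)$, and the second is
\begin{equation}\label{thetaH}
2^{\lfloor k/2\rfloor-1}\bigl(\Theta_{2n+1}(w+1)+\Theta_{2n+1}(w-1)\bigr)=\theta(w).
\end{equation}

By the splittings, a class $\om$ with these characters exists exactly when the stated lattice conditions hold. Note that for $\F=\C$ and odd $n$, the condition $\om(1)\in R(2n)$ adds nothing. Indeed $\theta(0)=0$, so $hg(0)$ is even, and $g(0)=0$ unless $4\mid d$.

Both characters of $\om'=\psi\om-\om$ vanish. Therefore $\om'=0$, unless $\F=\C$, $n$ is odd, and $d\equiv1,2,3\bmod8$. In that case $\om'$ is determined by $\om'(1)\in R(2n)=\Lambda/2$, which we now compute for $d=2\al$ or $2\al-1$.

We have $\psi U=\rho U$, where, since $m$ is even,
$$\rho=\left(\frac{(3+v)(1+2\la+\la v)}{3(1+2\la)}\right)^{-m}\equiv(1+v^4)^{-m/2}\bmod2.$$
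The operation $\psi$ acts on $R(2n)$ by a power of $(1+2\la)/3$, hence trivially. So $(\psi\om)(\rho)=\om(1)$. Also $\om'(v^i)=0$ for $i>0$, since $\om'(y_i)=0$. It follows that
$$\om'(1)=\om'(\rho)=\om(1-\rho)=\sum_{i\ge1}\binom{-m/2}i\om(y_{4i})\in\Lambda/2.$$

For these $d$, the value of $\theta(w)$ mod 4 depends only on $w$ mod 4. Since $y_{4i}$ is a multiple of $(L-1)^6$, and $(L-1)^6\in(4,L^4-1)$, the second character of $\om(y_{4i})$ is 0 mod 4. Thus $\om'=0$ if $k$ is odd. If $k$ is even, then $\om'=0$ exactly when the first character of the sum is 0 mod 4. Here $\al$ is odd and $hP_\al(n)$ is a unit, so this is (C3).
\end{proof}

Let $J$ be the fiber of $\psi-1$ on $KO$, which is the $K(1)$-local sphere. Given an even $\ell<2n$, let a prime denote the part of a Thom spectrum lying over $\F P^\ell\subset B$. Let $Z$ be the underlying nonequivariant spectrum of $Y_{k-1}$, so that there is a cofibration $Z\to X_{k-1}\to X_k$.

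\begin{lem}\label{facts}
{\rm a.} A solution lifts to an element of $\pi_0(J\w Y_k)^{hC_2}$ with Tate image $\iota$.

{\rm b.} The maps $KO_*X_k'\to KO_*X_k$ and $KO_*Z'\to KO_*Z$ are split injective.

{\rm c.} $KO_0(X_k/X_k')$ is torsion-free, and is $0$ for odd $k$. If $\F=\HH$, then $KO_0X_k=0$ for odd $k$. If $\F=\C$, then $KO_0(Z/Z')=0$ for even $k$.

{\rm d.} For odd $k$, the image of $J_0X'_k\to J_0X'_{k+16}$ is contained in the image of the boundary map from $\pi_1(J\w Y'_{k+16})^{tC_2}$.
\end{lem}
\begin{proof}
(a) We have $J^{tC_2}\simeq J\otimes\Q$, with homotopy only in degrees $0$ and $-1$. Since $B^{-T}$ has only even cells, $\pi_0(J\w Y_k)^{tC_2}$ injects into $\pi_0(KO\w Y_k)^{tC_2}$. So any lift will do.

(b) and (c) The classes $y_i$, or the powers of $\chi_2-2$, split $KO\w\F P^\ell_+$ compatibly with $KO\w B_+$. The complement is a wedge of copies of $KU$ if $\F=\C$, and of spectra $\Sigma^{4i}KO$ if $\F=\HH$. This gives (b) and the last claim of (c). The other groups in (c) are sums of groups $KU_{2j}(RP_k^\infty)$ or $KO_{4j}(RP^\infty_k)$. By the norm cofibration, each of these is the kernel of $\theta$ on $\Lambda$ or on $R(4j)$.

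(d) Let $z\in\pi_0(J\w Y_k')^{hC_2}$ be the norm of an element of $J_0X_k'$. Its Tate image is 0 and $k$ is odd, so its image in $KO$-theory is torsion, and hence is killed by 2. The group $\pi_1(KO\w Y'_{k+8})^{hC_2}$ is also killed by 2. Under periodicity, each map $Y'_j\to Y'_{j+8}$ acts in $KO$-theory as $\pm8(1-\la)$. So the first such map moves $z$ into the image of $\pi_1(KO\w Y'_{k+8})^{hC_2}$, and the second kills it.
\end{proof}

\section{Adams filtration of the axial class}\label{axsec}

Let $E$ be the quotient of $S(\F^\infty)\times S(\F^\infty)$ by $S(\F)\times C_2$, where $S(\F)$ acts diagonally and $C_2$ acts antipodally on the second factor. Then $E$ fibers over $\F P^\infty\times\F P^\infty$ with fiber $RP^{f-1}$. Let $x$ and $y$ be the mod 2 generators coming from the two factors of the base, and let $a=w_1(\la)$. We have $H^*E=\F_2[x,a]$ and $a^f=x+y$, so $H^*E$ is free over $\F_2[x,y]$.

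For a monomial ideal $\fa\subset\F_2[x,y]$, let $E_\fa$ be the part of $E$ lying over the cells $e^{fi}\times e^{fj}$ with $x^iy^j\notin\fa$. By Leray--Hirsch, $H^*(E,E_\fa)=\fa H^*E$. Put $\fm=(x^m,y^m)$. The orthonormal pairs in $\F^m$ give an inclusion $PT\subset E_\fm$.

Our axial class is the stable cohomotopy Euler class $\gamma$ of $f\la$ over $E$. It reduces to $x+y$ in cohomology, and we show that its powers obey the binomial theorem in the following sense.

\begin{thm}\label{binom}
For $0\le C\le 2n$, the restriction of $\gamma^C$ to $E_\fm$ has Adams filtration at least
$$\sigma=\min\{\nu\tbinom Ci:0\le i\le C,\ i\le n,\ C-i\le n\}.$$
\end{thm}

\begin{cor}\label{AF}
The class $e_k$ has Adams filtration at least $d/2-3\log_2d$.
\end{cor}
\begin{proof}
Let $\delta=\lceil d/f\rceil$ and $C=2n-\delta$, so that $fC\le N$. By Lemma \ref{red}, it suffices to estimate $\sigma$. For $i+j=\delta$, and with $(n)_i=n(n-1)\cdots(n-i+1)$, we have
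$$\binom{2n-\delta}{n-i}=\binom{2n}n\frac{(n)_i(n)_j}{(2n)_\delta}.$$
We may assume that $i\ge\delta':=\lceil\delta/2\rceil$. The denominator has valuation $\delta'+\nu((n)_{\delta'})$, and the numerator is divisible by $(n)_{\delta'}\,(i-\delta')!\,j!$. Since $\nu\binom{2n}n=\al$, we obtain
$$\sigma\ge\al-1-2\log_2(\delta+1)\ge d/2-3\log_2d.\qedhere$$
\end{proof}

We now prepare for the proof of Theorem \ref{binom}. Let $H$ be the mod 2 Eilenberg--MacLane spectrum, and write $W\langle t\rangle$ for the $(t-1)$-connected cover of a spectrum $W$. For $W$ bounded below and of finite type, an element of $\pi_tW$ has Adams filtration at least $s$ exactly when it lifts to
\begin{equation}\label{syn}
\pi_{t,s}W:=\pi_t\Tot\bigl((H^{\w\bullet+1}\w W)\langle t+s\rangle\bigr).
\end{equation}

Consider the cosimplicial mapping spectrum
$$\Gamma^p(\fa)=F\bigl(E^{-pf\la}/E_\fa^{-pf\la},\,H^{\w\bullet+1}\bigr).$$
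Its homotopy groups form the completed cobar complex of $\fa H^*E$, multiplied by a Thom class. In particular, inclusions of ideals induce injections on homotopy.

Choose a cellular approximation to the diagonal of each factor $\F P^\infty$, and lift the homotopy to $E$. The resulting map $E\to E\times E$ carries $E_{\fa\fb}$ into $E_\fa\times E\cup E\times E_\fb$ for all $\fa$ and $\fb$. It therefore gives pairings $\Gamma^p(\fa)\w\Gamma^q(\fb)\to\Gamma^{p+q}(\fa\fb)$ which are natural in both ideals. On homotopy groups, in each cosimplicial degree, they are restrictions of the commutative product in the absolute groups.

By a \emph{chain} we mean a sequence of monomial ideals $\fa_0\subset\fa_1\subset\cdots$, with $\fa_s=0$ for $s<0$. The spectra $\Tot(\Gamma^p(\fa_s)\langle t\rangle)$ form a bifiltered spectrum, increasing in $s$ and decreasing in $t$. Its total filtration is
$$\Phi_r^p(\fa)=\mathop{\rm hocolim}_{t-s\ge r}\ \Tot\bigl(\Gamma^p(\fa_s)\langle t\rangle\bigr).$$
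We say that $\gamma^p$ \emph{lifts to} the chain $\fa$ if its image in $\pi_0\Tot\Gamma^p((1))$ comes from $\pi_0\Phi^p_0(\fa)$. Informally, $\gamma^p$ is then a sum of terms of Adams filtration $s$ lying in $\fa_s$.

If $\fa_s\fb_{s'}\subset\fc_{s+s'}$ for all $s$ and $s'$, there are pairings $\Phi^p_r(\fa)\w\Phi^q_{r'}(\fb)\to\Phi^{p+q}_{r+r'}(\fc)$. So lifts can be multiplied. The associated graded of the total filtration is the wedge of the bigraded pieces, compatibly with pairings, because passage to the associated graded is monoidal \cite[\S3.2]{Lur}. Using the injectivity noted above, we obtain
\begin{equation}\label{gr}
\pi_0\bigl(\Phi^p_0(\fa)/\Phi^p_1(\fa)\bigr)=\bigoplus_{s\ge0}H^s\bigl(\pi_s\Gamma^p(\fa_s)/\pi_s\Gamma^p(\fa_{s-1})\bigr).
\end{equation}
Here $H^s$ is the cohomology of a cosimplicial group. The induced pairings on \eqref{gr} are cup products, so a symmetric pairing of chains gives a commutative product.

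\begin{lem}\label{square}
Define a chain $\fa^b$ by $\fa^b_s=(x^{2^{b-s}},y^{2^{b-s}})^{2^s}$ for $0\le s\le b$, and $\fa^b_s=(x,y)^{2^b}$ for $s\ge b$. Then $\gamma^{2^b}$ lifts to $\fa^b$.
\end{lem}
\begin{proof}
The bundle $f\la$ has a nowhere-zero section over $E_{(x,y)}=RP^{f-1}$. This gives the case $b=0$.

Suppose that $z$ is a lift of $\gamma^{2^b}$ to $\fa=\fa^b$, and let $\fb_s=\fa_s^2$. Since $\fa_s\fa_{s'}\subset\fb_{s+s'}$, the square $z^2$ is a lift of $\gamma^{2^{b+1}}$ to $\fb$. Write the image of $z$ in \eqref{gr} as $\sum z_s$. In the corresponding group for $\fb$, the cross terms of $(\sum z_s)^2$ cancel by commutativity. For $s\ge1$ we have $z_s^2=0$, because $\fa_s^2=\fb_s\subset\fb_{2s-1}$. Only $z_0^2$ remains. It is a square in cosimplicial degree 0, so it lies in the ideal $(x^{2^{b+1}},y^{2^{b+1}})=\fa_0^{b+1}$.

Now $\fa^{b+1}_s=\fb_{s-1}$ for $s\ge1$. So $\fa^{b+1}$ differs only in degree 0 from the shifted chain $(\fb_{s-1})$, whose $\Phi_0$ is $\Phi_1(\fb)$. Consequently
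$$\pi_0\bigl(\Phi_0(\fa^{b+1})/\Phi_1(\fb)\bigr)=H^0\bigl(\pi_0\Gamma(\fa_0^{b+1})\bigr),$$
and this group maps by inclusion to the summand $s=0$ of \eqref{gr} for $\fb$. It contains $z_0^2$. Hence $z^2$ comes from $\Phi_0(\fa^{b+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{binom}]
Let $C=\sum_l2^{b_l}$ be the binary expansion. Multiplying the lifts of Lemma \ref{square} gives a lift of $\gamma^C$ to the chain
$$\fc_s=\sum_{\sum s_l=s}\ \prod_l\fa_{s_l}^{b_l}.$$
The ideal $\fc_s$ is generated by monomials $x^iy^j=\prod x^{i_l}y^{j_l}$ with $i_l+j_l=2^{b_l}$ and $\nu\binom{2^{b_l}}{i_l}\le s_l$. Since the function $\al$ is subadditive,
$$\nu\tbinom Ci=\al(i)+\al(j)-\al(C)\le\sum_l\bigl(\al(i_l)+\al(j_l)-1\bigr)=\sum_l\nu\tbinom{2^{b_l}}{i_l}\le s.$$
Therefore $\fc_s\subset\fm$ for $s<\sigma$, and restriction to $E_\fm$ annihilates those terms of the bifiltered spectrum. So it maps $\pi_0\Phi_0^C(\fc)$ to $\pi_{0,\sigma}\D(E_\fm^{-Cf\la})$, as required.
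\end{proof}

\section{Completeness of the $K$-theory obstruction}\label{Jsec}

In this section we prove Theorem \ref{complete}. All implied constants are absolute.

The groups \eqref{syn} are the homotopy groups of the synthetic spectrum of $W^\w_2$; see \cite{Pst,BHS}. There are natural maps $\tau\colon\pi_{t,s}\to\pi_{t,s-1}$. A cofibration $U\to V\to W$ which is short exact in mod 2 homology gives an exact sequence
$$\pi_{t,s}U\to\pi_{t,s}V\to\pi_{t,s}W\to\pi_{t-1,s+1}U.$$
All cofibrations to which we apply this are of that kind. For $W\to W/2\to\Sigma W$, the boundary is a map $\tilde2\colon\pi_{t,s}W\to\pi_{t,s+1}W$ with $\tau\tilde2=2$.

We need two known results. The first is the vanishing theorem of Adams \cite{Ad}.
\begin{equation}\label{van}
\begin{gathered}
\pi_{t,s}S^0=0\text{ if }0<t<2s-3;\\
\pi_{t,s}W=0\text{ if $W$ is $(b-1)$-connected, $H^*W$ is $A_0$-free, and }t-b<2s-3.
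\end{gathered}
\end{equation}
Here $A_0$ is the subalgebra of the Steenrod algebra generated by $\mathrm{Sq}^1$. The second is the $v_1$-banded vanishing line for the Moore spectrum. It was announced by Mahowald and proved in \cite[\S\S13--15]{BHS}, and better constants are given in \cite{Ch}. We use it in this form.

\begin{thm}\label{moore}
There are constants $c$ and $r$ such that, for $t/5+c\le s\le t/2-c$, the map $\pi_{t,s}(S^0/2)\to J_t(S^0/2)$ is surjective and its kernel is killed by $\tau^r$.
\end{thm}

Let $F_{t,s}W$ be $\pi_t$ of the fiber of the map from the totalization in \eqref{syn} to $J\w W$. These groups have the same operations and exact sequences as $\pi_{t,s}$, and there is an exact sequence
$$\pi_{t+1,s-1}W\to J_{t+1}W\to F_{t,s}W\to\pi_{t,s}W\to J_tW.$$
The next lemma extends Theorem \ref{moore} to complexes whose dimension is small compared with the stem. Its proof is postponed to the end of the section.

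\begin{lem}\label{band}
Let $t$ be large and $\log_2t\le q\le t^{4/9}$. Let $W$ be a finite spectrum with cells in dimensions $0,\dots,q$, whose cellular boundary is zero mod $2$. If $|s-t/2|\le q$, then $F_{t,s}W$ is killed by $\tau^{O(q^2)}$.
\end{lem}

We treat odd codimension first. For odd $k$, the cohomology of each of $X_k$, $X_k'$, and $X_k/X_k'$ is $A_0$-free, and their homotopy groups are finite 2-groups.

\begin{prop}\label{odd}
Let $k$ be odd. If $y\in\pi_{-1}X_k$ has Adams filtration at least $d/2-d^{3/7}$ and maps to $0$ in $J_{-1}X_k$, then $y=0$.
\end{prop}
\begin{proof}
Let $q=d^{3/7}$ and $s=\lceil d/2-q\rceil$, and let $\ell$ be the least even integer with $\ell\ge2q+4$. Let $W_j$ be the fiber of $X_k'\to X'_{k+8j}$. It is a finite complex with cells in dimensions from $-d$ to $-d+f\ell+8j-1$.

By \eqref{van}, $\pi_{-1,s}$ vanishes on $X_k/X_k'$ and on $X'_{k+8\ell}$. So $y$ comes from an element $y'\in\pi_{-1,s}W_\ell$.

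By Lemma \ref{facts}.c, every element of $J_0(X_k/X_k')$ comes from $KO_1(X_k/X_k')$. By \ref{facts}.b, it therefore lifts to $J_0X_k$. Thus $J_{-1}X_k'\to J_{-1}X_k$ is injective. Consequently the image of $y'$ in $J_{-1}W_\ell$ is the boundary of some $z\in J_0X'_{k+8\ell}$.

By Lemma \ref{facts}.d, the image of $z$ in $J_0X'_{k+8\ell+16}$ comes from the Tate spectrum. The Tate spectrum is independent of $k$, so this image comes from $J_0X_k'$. Hence $y'$ maps to 0 in $J_{-1}W_{\ell+2}$, and its image in $\pi_{-1,s}W_{\ell+2}$ lifts to $F_{-1,s}W_{\ell+2}$. Lemma \ref{band}, applied to $\Sigma^dW_{\ell+2}$ in stem $d-1$, shows that this lift is killed by a power of $\tau$. Therefore $y=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete}]
Lift the solution to $\om\in\pi_0(J\w Y_k)^{hC_2}$ by Lemma \ref{facts}.a. Then $e_k$ maps to 0 in $J_{-1}X_k$. If $k$ is odd, Corollary \ref{AF} and Proposition \ref{odd} give $e_k=0$.

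Let $k$ be even. The spectrum $Z$ has cells in dimensions $fi-d-1$. Apply \eqref{chase} to the cofibration
$$J\w Y_{k-1}\to J\w Y_k\to J\w\Sigma C_{2+}\w Z.$$
It shows that the underlying class of $\om$ is, up to sign, an element $z\in J_{-1}Z$ which has the same image as $e_{k-1}$ in $J_{-1}X_{k-1}$. After changing the sign of $h$ if necessary, the rational image of $z$ is $h$ times the class of the $(-1)$-cell. We will realize $z$, slightly modified, by a homotopy class of high filtration.

Let $q=2\al^{1/5}$ and $s=\lceil d/2-q\rceil$, and let $\ell$ be the least even integer with $\ell\ge2q+4$. By Corollary \ref{AF}, $e_{k-1}$ has filtration at least $s$. By hypothesis, $2^s$ divides $h$.

\smallskip
\emph{Step 1. There is $z_1\in\pi_{-1,s}(Z/Z')$ with the same rational image as $z$.}
If $h=0$, take $z_1=0$. Otherwise, let $Z^\circ$ be the $(-2)$-skeleton of $Z$. Then $h$ times the bottom cell of $Z/Z^\circ$ lies in $\pi_{-1,s}(Z/Z^\circ)$. Its boundary lies in $\pi_{-2,s+1}(Z^\circ/Z')$. The cells of $Z^\circ/Z'$ contribute stems $d-1-fi$ with $\ell<i<d/f$. These stems are positive and less than $2s-1$, so the group is 0 by \eqref{van}. This gives $z_1$.

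\smallskip
\emph{Step 2. We may assume that $z$ and $z_1$ agree in $J_{-1}(Z/Z')$.}
By \eqref{van}, we have $\pi_{-1,s}(X_{k-1}/X'_{k-1})=0$. So $e_{k-1}$ and $z_1$ both map to 0 in this quotient, and hence $z-z_1$ maps to 0 in $J_{-1}(X_{k-1}/X'_{k-1})$. By Lemma \ref{facts}.c, the kernel of
$$KO_{-1}(Z/Z')\to KO_{-1}(X_{k-1}/X'_{k-1})$$
is isomorphic to $KO_0(X_k/X_k')$, which is torsion-free. Since $z-z_1$ is rationally trivial, its image in $KO_{-1}(Z/Z')$ is 0. Thus $z-z_1$ comes from $KO_0(Z/Z')$.

If $\F=\C$, that group is 0. If $\F=\HH$, lift the element to $KO_0Z$ by \ref{facts}.b, and subtract its image in $J_{-1}Z$ from $z$. This does not change the image of $z$ in $J_{-1}X_{k-1}$, because $KO_0X_{k-1}=0$.

\smallskip
\emph{Step 3. The class $z$ comes from $\pi_{-1,s'}Z$, where $s'=s-O(q^2)$.}
By Step 2, the boundary of $z$ in $F_{-2,s+1}Z$ maps to 0 in $F_{-2,s+1}(Z/Z')$. So it comes from $F_{-2,s+1}Z'$. By Lemma \ref{band}, applied to $\Sigma^{d+1}Z'$ in stem $d-1$, this group is killed by $\tau^{O(q^2)}$. Hence $z$ is the image of some $\tilde z\in\pi_{-1,s'}Z$.

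\smallskip
The difference between $e_{k-1}$ and the image of $\tilde z$ in $\pi_{-1}X_{k-1}$ has filtration at least $d/2-O(\al^{2/5})$, and it vanishes in $J$-homology. It is 0 by Proposition \ref{odd}, applied to $k-1$. Since $Z\to X_{k-1}\to X_k$ is null, $e_k$ is 0 after 2-completion. But $e_k$ is the image of $e_{k-1}$, so it has 2-power order. Hence $e_k=0$, and Lemma \ref{red} gives the immersion.
\end{proof}

It remains to prove the lemma.

\begin{proof}[Proof of Lemma \ref{band}]
After enlarging $c$, Theorem \ref{moore} shows that $F_{t',s'}(S^0/2)$ is killed by $\tau^r$ whenever $t'/5+c\le s'\le t'/2-c$. The skeleta of $W$ filter $W/2$ by $q+1$ wedges of Moore spectra. So $F_{t+1,s'}(W/2)$ is killed by $\tau^{r(q+1)}$, provided that
\begin{equation}\label{range}
(t+1)/5+c+r(q+1)\le s'\le(t-q)/2-c.
\end{equation}
For such $s'$, the exact sequence of $W/2$ shows that $\tau^{r(q+1)}$ kills every element of $F_{t,s'}W$ which is killed by $\tilde2$.

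Let $x\in F_{t,s}W$. Applying \eqref{van} to each cell gives $\pi_{t,s'}W=0$ for $s'\ge t/2+2$. So $\tilde2^{a_1}x$ comes from $J_{t+1}W$ for some $a_1=O(q)$.

For $j>0$, the group $\pi_jJ$ is killed by $2^{\nu(j+1)+2}$. The sum of these exponents over the stems $j=t+1-q,\dots,t+1$ is $O(q+\log t)=O(q)$. Thus $J_{t+1}W$ is killed by $2^{a_2}$ with $a_2=O(q)$. With $a=a_1+a_2$, we conclude that $\tilde2^a\tau^{a_2}x=0$.

Choose $a_3=O(q)$, with $a_3\ge a_2$, such that $s-a_3+a\le(t-q)/2-c$, and put $x'=\tau^{a_3}x$. Then $\tilde2^ax'=0$. The first paragraph, applied to $\tilde2^{a-1}x'$, gives $\tilde2^{a-1}\tau^{r(q+1)}x'=0$. Repeating this $a$ times gives $\tau^{ar(q+1)}x'=0$. All filtrations which occur are at least $t/2-O(q^2)$, so \eqref{range} holds at each step when $t$ is large.
\end{proof}

\section{The exceptional values of $n$}\label{denssec}

For an exceptional $n$, the solutions in the conditional dimension have degree of small valuation. To immerse, one would need a stable homotopy class of $Z$ with that Hurewicz image, and Step 1 above no longer provides it. This is an instance of the problem of James numbers \cite{CK}, which we do not solve. We show only that such $n$ are rare.

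\begin{proof}[Proof of Proposition \ref{dens}]
Put $z=t^2/4$. The series
$$(u/t)^2=\sum_{i\ge0}\frac{2^{2i+1}}{(2i+2)!}z^i=1+\frac z3+\cdots,\qquad\frac{\sinh t}t=\sum_{i\ge0}\frac{4^i}{(2i+1)!}z^i$$
both lie in $\Z_2[[z]]$. Let $\varphi(z)=(t/u)^2$. Then each of $P_{2j}(0)$, $P_{2j+1}(1)$, and $Q_j(1)$ has the form $4^{-j}G(m)$ or $4^{-j}G(2m)$, where
$$G(m)=[z^j]\,\chi(z)\varphi(z)^m=\sum_{i\le j}\binom mi[z^j]\,\chi\cdot(\varphi-1)^i$$
for a fixed series $\chi\in1+z\Z_2[[z]]$.

When one of (C1), (C2), (H1), (H2) holds, its denominator has the least valuation of any value of its polynomial. In each case the relevant $j$ satisfies $2j\ge\al-1$. So if $n$ is exceptional, the corresponding value of $G$ is divisible by $2^b$, where $b=\lfloor\al^{1/5}\rfloor-1$.

The polynomial $G$ takes $\Z_2$ to $\Z_2$. It has degree $j$, and its leading coefficient is a unit divided by $j!$. For any $\kappa\in\overline\Q_2$, choose $\kappa'\in\Z_2$ closest to $\kappa$. Then $\nu(m-\kappa)\le\nu(m-\kappa')$ for all $m\in\Z_2$, so the average of $\nu(m-\kappa)$ over $\Z_2$ is at most 1. Factoring $G$, we see that the average of $\nu(G(m))$ is at most $j-\nu(j!)=\al(j)$.

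Hence the set of $m\in\Z_2$ for which $2^b$ divides $G(m)$ or $G(2m)$ has measure $O(\al^{-1/5}\log\al)$. This set is a union of residue classes mod $2^\beta$, where $\beta=b+\lceil\log_2(j+1)\rceil$.

Now count the integers $n<2^K$. By Chebyshev's inequality, all but a proportion $O(K^{-1/3})$ of them have $|\al(n)-K/2|\le K^{2/3}$. Fix a value of $\al(n)$ in this range, so that $\beta=O(K^{1/5})$. Among the $n<2^K$ with this value, the proportion lying in a given class mod $2^\beta$ is at most
$$\left(\frac{K/2+K^{2/3}}{K-\beta}\right)^\beta=O(2^{-\beta}).$$
At most two polynomials $G$ are relevant for each value of $\al(n)$. Therefore the proportion of $n<2^K$ which are exceptional or have $\al<\al_0$ is $O(K^{-1/5}\log K)$.
\end{proof}

\end{document}
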